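# Spectral Universality without Strong Convexity: The LASSO and the Donoho–Tanner Transition for Incoherent Sensing Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dudeja, Sen and Lu showed that a strongly convex regularized least squares (RLS) estimator depends on a randomly signed sensing matrix asymptotically only through its spectrum. They require each power of the Gram matrix to be entrywise within $N^{-1/2+\epsilon}$ of a multiple of the identity. We strengthen their theorem in three ways.

1. The tolerance $N^{-1/2+\epsilon}$ may be replaced by any sequence that decays faster than all powers of $1/\log N$.
2. With positive noise and a mild condition on the prior, strong convexity is unnecessary for even regularizers with a unique minimizer. This determines the limiting law and mean squared error of the LASSO on the whole class.
3. For every real incoherent tight frame, including deterministic ones, exact recovery of a random sparse signal by $\ell_1$ minimization has a sharp transition at the Gaussian threshold of Donoho and Tanner.

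The proofs rest on a state evolution theorem that holds for each coordinate separately.

## 1. Introduction

Exact asymptotics for high-dimensional regression are usually derived for Gaussian or rotationally invariant sensing matrices. Experiments show that the formulas remain accurate for subsampled Fourier and Hadamard matrices, and even for deterministic frames. The best known example is the phase transition of $\ell_1$ minimization [DT09, MJGD].

Dudeja, Sen and Lu [DSL] explained this universality for strongly convex objectives. Their theorem does not cover the LASSO with fewer measurements than unknowns, or basis pursuit. A recent survey lists the removal of strong convexity as an open problem [M+].

For Gaussian matrices, strong convexity is replaced by a lower bound on the singular values of all submatrices with few columns. Structured matrices have no such bound. For example, the kernel of the spikes-and-Hadamard frame contains vectors with $O(\sqrt N)$ nonzero entries. Moving along one of them can change the mean squared error by a constant while barely changing the LASSO objective. Approximate optimality therefore does not locate the estimator. We work instead with exact optimality conditions, one coordinate at a time.

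### 1.1 Model, Estimators, and Assumptions

The data are $y=X\beta_\star+\epsilon$, where $X\in\mathbb R^{M\times N}$ and $N\to\infty$. An RLS estimator is any

$$\hat\beta\in\arg\min_\beta\ \tfrac12\|y-X\beta\|^2+\sum_{i=1}^N\rho(\beta_i).\tag{1}$$

**Assumption 1 (Signal and noise).** The coordinates of $\beta_\star$ are independent copies of a variable $\mathsf B$ with all moments finite, and $\epsilon\sim\mathcal N(0,\sigma^2I)$. The objects $\beta_\star,\epsilon,X$ are independent.

**Assumption 2 (Regularizer).** The function $\rho:\mathbb R\to\mathbb R$ is convex and tends to $\infty$ at $\pm\infty$.

Let $\eta(u;\zeta)=\arg\min_x\{\zeta\rho(x)+(u-x)^2/2\}$. For a fixed step size $\zeta>0$, the proximal gradient method is

$$\beta^1=\eta(X^\top y;\zeta),\qquad \beta^{t+1}=\eta\big(\beta^t-\zeta X^\top(X\beta^t-y);\zeta\big).\tag{2}$$

### 1.2 Main Results

A sequence is *negligible* if it is $O((\log N)^{-k})$ for every $k$. We write $\|K\|_\infty$ for the largest absolute entry of $K$.

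**Definition 1 (Universality class).** Let $\mu$ be a compactly supported probability measure on $[0,\infty)$. We write $X\in\mathscr U_{\log}(\mu)$ if $X=JS$, where $S$ is a diagonal matrix of independent uniform signs, $J$ is deterministic, and $A=J^\top J$ satisfies:

1. $\|A\|=O(1)$;
2. $N^{-1}\operatorname{tr}A^k\to\int\lambda^k\,d\mu$ for each $k$;
3. $\|A^k-N^{-1}(\operatorname{tr}A^k)I\|_\infty$ is negligible for each $k$.

The class $\mathscr U(\mu)$ of [DSL] requires $O(N^{-1/2+\epsilon})$ for all $\epsilon>0$ in item 3, so it is contained in $\mathscr U_{\log}(\mu)$.

**Definition 2 (Convergence).** For a random $v\in\mathbb R^{N\times k}$ with rows $v_i$, we write $(v;\beta_\star)\Rightarrow(\mathsf V;\mathsf B)$ if $N^{-1}\sum_ih(v_i;\beta_{\star i})\to\mathbb Eh(\mathsf V;\mathsf B)$ in probability for every continuous $h$ satisfying, for some $L$ and $D$,

$$|h(0;\beta)|\le L(1+|\beta|^D),\qquad |h(x;\beta)-h(x';\beta)|\le L\|x-x'\|(1+\|x\|+\|x'\|+|\beta|^D).$$

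These are the test functions used in [DSL]. They include the squared error.

**Definition 3 (Tame prior).** We call $\mathsf B$ *tame* if the law of $\mathsf{SB}+s\mathsf Z$ satisfies a Poincaré inequality for every $s>0$. Here and below, $\mathsf S$ is an independent uniform sign and $\mathsf Z$ is an independent standard Gaussian.

The limit of the estimator is described by two scalars $\omega,\tau>0$. For $\mu\ne\delta_0$, put

$$\alpha=\int\frac{\lambda}{\lambda+\omega}d\mu,\quad \gamma=\frac{\omega\alpha}{1-\alpha},\quad \psi(\lambda)=\frac{\gamma-\lambda}{\alpha(\lambda+\omega)},\quad c_1=\int\psi^2d\mu,\quad c_2=\int\frac{\lambda\,d\mu}{\alpha^2(\lambda+\omega)^2}.$$

With $\eta_\gamma=\eta(\cdot\,;1/\gamma)$, the fixed point equations are

$$\mathbb E\,\eta_\gamma'(\mathsf B+\tau\mathsf Z)=\alpha,\qquad \tau^2=c_1\,\mathbb E\big(\eta_\gamma(\mathsf B+\tau\mathsf Z)-\mathsf B-\alpha\tau\mathsf Z\big)^2+\sigma^2c_2.\tag{3}$$

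**Theorem 1.** Let $X\in\mathscr U_{\log}(\mu)$, and let Assumptions 1 and 2 hold.

1. *Proximal iterates.* For each fixed $T$, $(\beta^1,\dots,\beta^T;\beta_\star)$ converges to a limit that depends on $X$ only through $\mu$.
2. *Strongly convex objectives.* If $\rho$ is strongly convex or $\liminf\lambda_{\min}(A)>0$, the same holds for $(\hat\beta;\beta_\star)$.
3. *Without strong convexity.* Suppose that $\rho$ is even with $\rho(x)>\rho(0)$ for $x\ne0$. Suppose also that $\sigma>0$, $\mu\neq\delta_0$, $\mathsf B$ is tame, and $\mathbb E\rho(\mathsf B)<\infty$. Then (3) has a solution. For any solution and any measurable choice of minimizer in (1),
$$(\hat\beta;\beta_\star)\Rightarrow\big(\eta_\gamma(\mathsf B+\tau\mathsf Z);\mathsf B\big).$$

Claims 1 and 2 contain the main theorem of [DSL]. Claim 3 covers the LASSO $\rho(x)=\lambda_1|x|$ for every $\lambda_1>0$, with no condition on the smallest singular values of $X$.

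Our second theorem concerns the noiseless problem

$$\min_\beta\|\beta\|_1\quad\text{subject to}\quad X\beta=X\beta_\star.\tag{4}$$

For Gaussian $X$ and a fraction $\chi\in(0,1)$ of nonzero coordinates, the critical value of $M/N$ is [Don, ALMT]

$$\delta_*(\chi)=\min_{a\ge0}\Big\{\chi(1+a^2)+(1-\chi)\,\mathbb E(|\mathsf Z|-a)_+^2\Big\}.\tag{5}$$

**Theorem 2.** Let $X$ be a deterministic real $M\times N$ matrix of rank $M$, with $M/N\to\delta\in(0,1)$. Suppose that the orthogonal projection $P$ onto its row space satisfies, for large $N$,

$$\|P-(M/N)I\|_\infty\le\exp\big(-(\log\log N)^5\big).\tag{6}$$

Let the signs of the coordinates of $\beta_\star$ be independent, equal to $+1,-1,0$ with probabilities $\chi/2,\chi/2,1-\chi$. The nonzero magnitudes are arbitrary. With probability tending to one:

1. if $\delta>\delta_*(\chi)$, then $\beta_\star$ is the unique solution of (4);
2. if $\delta<\delta_*(\chi)$, then $\beta_\star$ is not a solution of (4).

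**Organization.** Section 2 gives examples and Section 3 discusses earlier work. Theorems 1 and 2 are proved in Sections 4 and 5. Both use Theorem 3, which is proved in Section 6. Two technical arguments are left to the appendices.

**Notations.** The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, and $\|\cdot\|_F$ the Frobenius norm. Scalar functions act on vectors coordinatewise. Constants $c,C$ do not depend on $N$. We put $\operatorname{soft}(x;a)=\operatorname{sign}(x)(|x|-a)_+$ and $p_N=\lceil\log N\rceil$. A random variable is *negligible* if its $L^{p_N}$ norm is. Taking a maximum of $N^2$ variables increases that norm by a factor of at most $e^2$.

We use the following standard results.

**Fact 1.** Let $p\ge2$.

(a) [Pis] A Lipschitz function $F$ of a standard Gaussian vector $\xi$ satisfies $\|F-\mathbb EF\|_{L^p}\le C\sqrt p\,\big\|\|\nabla F\|\big\|_{L^p}$.

(b) [Cha, NP] Let $\xi'$ be an independent copy of $\xi$, and put $\xi^\theta=\theta\xi+\sqrt{1-\theta^2}\,\xi'$. For Lipschitz $F,G$,
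$$\operatorname{Cov}(F,G)=\int_0^1\mathbb E\langle(\nabla F)(\xi^\theta),\nabla G(\xi)\rangle\,d\theta.$$

(c) [BBLM] Inequality (a) also holds for functions of independent Bernoulli variables. There the $k$th coordinate of $\nabla F$ is the change in $F$ when the $k$th variable is flipped.

(d) [Led] If independent variables satisfy Poincaré inequalities with a common constant, then every 1-Lipschitz function of them satisfies $\mathbb P(|F-\mathbb EF|\ge u)\le Ce^{-cu}$.

## 2. The Universality Class: Examples

**Tight frames.** If $XX^\top=I$, then $P=X^\top X$, and (6) is a condition on the norms and inner products of the columns. It holds for spikes and sines, for spikes and Hadamard, and for real equiangular tight frames. It holds almost surely for randomly subsampled Hadamard and cosine transforms. In all these cases the left side of (6) is $O(N^{-1/2+\epsilon})$ [DSL, Section 2].

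**Small blocks.** Let $J$ be block diagonal with blocks $[I\ \ H]/\sqrt2$ of width $n$, where $H$ is an orthogonal Hadamard matrix. Then $\|A^k-I/2\|_\infty=(2n)^{-1/2}$ for all $k\ge1$. Membership of $JS$ in $\mathscr U(\mu)$ requires $n=N^{1-o(1)}$. Both of our theorems apply already for $n\ge\exp(2(\log\log N)^5)$.

Some decay of logarithmic type is necessary in Theorem 2. Take $n\asymp\log N$ with $\chi^n\ge N^{-1/2}$, so that the left side of (6) is $O((\log N)^{-1/2})$. With high probability the support of $\beta_\star$ contains a whole block. Its columns are then linearly dependent, and unique recovery fails, however small $\chi>0$ is.

**Priors.** By Muckenhoupt's criterion [Muc], a smooth, positive, even density $f$ satisfies a Poincaré inequality if $-f'(x)/f(x)\ge c>0$ for large $x$. This tail property is preserved by finite mixtures. Hence every finite mixture of bounded and log-concave laws is tame. This includes finitely supported, Bernoulli–Gaussian and Bernoulli–Laplace priors.

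## 3. Related Work

**Gaussian and rotationally invariant matrices.** Bayati and Montanari [BM] computed the LASSO risk for Gaussian matrices by approximate message passing (AMP). Vector AMP (VAMP) [MP, RSF] plays the same role for rotationally invariant matrices [GAK, LS, TYR]. Equations (3) are its fixed point equations, reparametrized. Starting such an iteration in its stationary law follows [Bol, DM].

**Universality for structured matrices.** Universality of first order methods was proved by moment and diagram expansions in [DLS, DSL, WZF]. Gorini, Jones, Kunisky and Pesenti [GJKP] treat deterministic matrices, such as slightly modified Hadamard matrices, without random signs. These results concern averages over coordinates, and for structured matrices they assume delocalization at scale $N^{-1/2+o(1)}$. Entrywise results are known for matrices with independent entries [Han]. Our reduction of (2) to VAMP is that of [DSL], which builds on [CMW]. Our proof of state evolution uses Stein kernels [Cha, NP] in place of moment expansions.

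**Compressed sensing.** Bayati, Lelarge and Montanari [BLM] proved universality of (5) for independent entries. We borrow their idea of building a dual certificate by message passing. Donoho and Tanner [DT10] proved universality for orthants and hypercubes.

For general incoherent frames, the known guarantees for (4) allow sparsity of order $M/\log N$ [Tro2]. Chen, Zhang, Ji, Dong and Liu [C+] recently reached sparsity $cM$ for randomly subsampled bounded unitary matrices, with a small unspecified constant $c$. Their guarantee holds for all signals on a random support at once. Theorem 2 assumes random signs, but it gives the exact threshold and needs no randomness in the matrix.

The repeated truncation in Lemma 8 goes back to [LV]. A close variant, which also uses oddness and Gaussian concentration, appears in [C+] with fresh random rows in each round. Lemma 5 is related to the limit theorems for random subframes in [Kun].

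## 4. Proof of Theorem 1

**Roadmap.** Section 4.1 states the results on VAMP, and Section 4.2 deduces claims 1 and 2. Section 4.3 proves two estimates for exact minimizers that hold for arbitrary matrices. Section 4.4 combines them with a convergent VAMP iteration to prove claim 3.

### 4.1 An Entrywise Universality Principle for VAMP

Partition $[N]$ into a fixed number of blocks, each of size at least $cN$. Theorem 1 needs one block and Theorem 2 needs two. Let $\mathcal D$ be the set of bounded sequences of diagonal matrices that are constant on each block. Let $\langle K\rangle$ be the diagonal matrix obtained by averaging the diagonal of $K$ over each block. We call $K$ *centered* if $\langle K\rangle=0$.

**Definition 4 (Generic algebra).** Let $\mathfrak A$ be an algebra of sequences of deterministic $N\times N$ matrices, each sequence bounded in operator norm. It is *generic* if it contains $\mathcal D$, is closed under transposition, and $\|K-\langle K\rangle\|_\infty$ is negligible for every $K\in\mathfrak A$.

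**Definition 5 (Smooth VAMP).** The *inputs* $\xi=(\xi^1,\dots,\xi^m)$ are independent $\mathcal N(0,I_N)$ vectors. The *iterates* are

$$z^t=\Psi_t\,f_t(z^1,\dots,z^{t-1};\xi),\qquad t\le T,$$

where $T$ is fixed and each $\Psi_t$ is a centered element of a generic algebra $\mathfrak A$. The functions $f_t$ may depend on $N$ and on the block. They are smooth and odd in all their arguments jointly. Each of their derivatives of positive order is bounded uniformly in $N$.

The *state evolution* assigns to coordinate $i$ a centered Gaussian vector $Z_i=(Z_i^t)_{t\le T}$, independent of $\Xi\sim\mathcal N(0,I_m)$. With $F_i^t=f_t(Z_i;\Xi)$, it is defined recursively by

$$\operatorname{diag}(\mathbb EZ_i^sZ_i^t)_i=\langle\Psi_s\Phi^{st}\Psi_t^\top\rangle,\qquad\Phi^{st}=\operatorname{diag}(\mathbb EF_i^sF_i^t)_i.\tag{7}$$

We require the $f_t$ to be *divergence-free*: $\mathbb E\,\partial_{z^s}f_t(Z_i;\Xi)=0$ for all $s<t$ and all $i$.

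**Theorem 3.** Consider a smooth VAMP algorithm. Let $\varphi$ be a smooth function, possibly depending on $N$, such that it and each of its derivatives are bounded by polynomials that do not depend on $N$. Then

$$\max_i\big|\mathbb E\varphi(z_i;\xi_i)-\mathbb E\varphi(Z_i;\Xi)\big|\qquad\text{and}\qquad\max_{i,t,a}\mathbb E\big(\partial z_i^t/\partial\xi_i^a\big)^2$$

are negligible.

For averages over coordinates, less regularity is enough. Call a Borel function $f(z;\xi)$ *admissible* if it is jointly odd, Lipschitz in $z$ uniformly in $\xi$, and $f(0;\Xi)\in L^2$. Let $A$ be as in Definition 1. A *Lipschitz VAMP algorithm* is an iteration

$$z^t=\psi_t(A)f_t(z^1,\dots,z^{t-1};\xi),$$

where $f_t$ is admissible, $\psi_t$ is continuous, $\int\psi_t\,d\mu=0$, and neither function depends on $N$. Its state evolution is

$$\mathbb EZ^sZ^t=\Big(\int\psi_s\psi_t\,d\mu\Big)\mathbb EF^sF^t,\qquad F^t=f_t(Z;\Xi).$$

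We require $\mathbb EZ^sF^t=0$ for all $s,t$. By Gaussian conditioning, it is enough to check this for the $z^s$ on which $f_t$ depends.

**Corollary 1.** Every Lipschitz VAMP algorithm has the following properties.

(a) Let $H$ be Borel with $H(0;\Xi)\in L^1$ and
$$|H(z;\xi)-H(z';\xi)|\le\|z-z'\|\big(L(\xi)+C\|z\|+C\|z'\|\big),\qquad L(\Xi)\in L^2.$$
Then $N^{-1}\sum_iH(z_i;\xi_i)\to\mathbb EH(Z;\Xi)$ in $L^1$.

(b) Fix $a$, and obtain $\xi^{(i)}$ from $\xi$ by resampling the entry $\xi_i^a$. Then $N^{-1}\sum_i\mathbb E\big(z_i^t(\xi^{(i)})-z_i^t(\xi)\big)^2\to0$.

The proof is an approximation argument, given in Appendix A. The next lemma shows that the iterations we construct converge.

**Lemma 1.** Let $W^0,W^1,\dots$ be centered and jointly Gaussian, with $\operatorname{Var}W^0=\tau^2$. Let $f$ be a Lipschitz function, possibly depending on randomness independent of the $W^t$. Suppose that, for some $k_1,k_2\ge0$,

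$$\mathbb EW^{s+1}W^{t+1}=k_1\,\mathbb Ef(W^s)f(W^t)+k_2,\qquad\tau^2=k_1\,\mathbb Ef(W^0)^2+k_2.$$

Then every $W^t$ has variance $\tau^2$, and $\mathbb E(W^{t+1}-W^t)^2\le4\tau^2\vartheta^t$, where $\vartheta=k_1\mathbb Ef'(W^0)^2$.

*Proof.* The first claim follows by induction. Next,
$$\mathbb E(W^{t+2}-W^{t+1})^2=k_1\mathbb E\big(f(W^{t+1})-f(W^t)\big)^2.$$
Expand $f$ in Hermite polynomials and use $1-r^k\le k(1-r)$ for $|r|\le1$. This bounds the right side by $\vartheta\,\mathbb E(W^{t+1}-W^t)^2$. ∎

### 4.2 The Proximal Method and Strongly Convex Objectives

Call a vector *representable* if it equals $F(z;\xi)$ for some Lipschitz VAMP algorithm and some admissible $F$. Admissible functions of representable vectors are representable.

So is $\phi(A)F(z;\xi)$ for any continuous $\phi$. To see this, write $F=F_0+\sum_sk_sz^s$, where $F_0(Z;\Xi)$ is uncorrelated with $Z$. With a bar denoting the $\mu$-integral,

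$$\phi(A)F=(\phi-\bar\phi)(A)F_0+\bar\phi F_0+\sum_sk_s\Big[(\phi\psi_s-\overline{\phi\psi_s})(A)f_s+\overline{\phi\psi_s}\,f_s\Big].$$

Each term that contains $A$ can be appended to the algorithm as a new iterate. The functions and coefficients produced depend on $X$ only through $\mu$.

Realize $S_{ii}$ as $\operatorname{sign}\xi_i^1$, and $\beta_{\star i}$ as a function of $|\xi_i^1|$. Then $b=S\beta_\star$ is an odd function of $\xi^1$. The noise enters (1) and (2) only through $J^\top\epsilon$, which we realize as $\sigma A^{1/2}\xi^2$. Put $x^t=S\beta^t$ and $d=Ab+\sigma A^{1/2}\xi^2$. Then

$$x^1=S\eta(Sd;\zeta),\qquad x^{t+1}=S\eta\big(S(x^t-\zeta(Ax^t-d));\zeta\big).$$

The map $(x;\xi)\mapsto\operatorname{sign}(\xi^1)\,\eta(\operatorname{sign}(\xi^1)x;\zeta)$ is admissible, whether or not $\rho$ is even. Hence the $x^t$ are representable, and Corollary 1(a) proves claim 1.

For claim 2, choose $\zeta$ with $\zeta\|A\|\le1$ for all $N$. The update (2) is then a contraction with a constant $\vartheta<1$ independent of $N$, and its fixed point is $\hat\beta$. Hence

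$$\|\beta^t-\hat\beta\|\le\frac{\vartheta^{t-1}}{1-\vartheta}\|\beta^2-\beta^1\|.$$

Since $\mathbb E\|\beta^2-\beta^1\|^2=O(N)$, the limiting variables in claim 1 form a Cauchy sequence in $L^2$. By the Cauchy–Schwarz inequality, $(\hat\beta;\beta_\star)$ converges to their limit. ∎

### 4.3 Two Estimates for Arbitrary Sensing Matrices

Let $J$ be any matrix, and put $\mathcal L_y(x)=\frac12\|y-Jx\|^2+\sum_j\rho(x_j)$. For a minimizer $x$, put $r=y-Jx$ and $v=J^\top r$. Then $v_j\in\partial\rho(x_j)$ for every $j$. All minimizers give the same $r$ and $v$.

**Lemma 2.** Let $(x,r,v)$ and $(x',r',v')$ correspond to data $y$ and $y'$.

(a) For every $i$, $(v_i-v_i')(x_i-x_i')\le\|y-y'\|^2/4$.

(b) If $y'=y+\Delta Je_i$ with $\Delta\in\mathbb R$, then $(v_i'-v_i)^2\le2\|J\|^2\big[\rho(x_i+\Delta)-\rho(x_i)-\Delta v_i\big]$.

*Proof.* Each product $(v_j-v_j')(x_j-x_j')$ is nonnegative. Their sum is
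$$\langle r-r',y-y'\rangle-\|r-r'\|^2\le\|y-y'\|^2/4,$$
which proves (a).

For (b), the subgradient inequality gives
$$\mathcal L_{y'}(x')\ge\mathcal L_y(x)+\langle r,y'-y\rangle+\tfrac12\|r-r'\|^2,$$
and $\langle r,y'-y\rangle=\Delta v_i$. On the other hand,
$$\mathcal L_{y'}(x')\le\mathcal L_{y'}(x+\Delta e_i)=\mathcal L_y(x)+\rho(x_i+\Delta)-\rho(x_i).$$
Combine the two inequalities with $|v_i'-v_i|\le\|J\|\|r-r'\|$. ∎

The next lemma shows that a minimizer cannot carry much mass on a few coordinates, even when the kernel contains sparse vectors.

**Lemma 3.** Let $\rho$ be as in claim 3. Let $y=Kw$, where $\|K\|=O(1)$ and the coordinates of $w$ are independent, symmetric, and satisfy Poincaré inequalities with a common constant. Then, for all $i$ and all $u\ge1$,

$$\mathbb P\big(\text{some minimizer of }\mathcal L_y\text{ has }|x_i|\ge u\big)\le Ce^{-c\sqrt u}.$$

*Proof.* Let $E$ be the closed set of $w$ for which some minimizer has $x_i\ge u$. We may assume it is nonempty. Since $\rho$ is even, $-E$ is the corresponding set for $x_i\le-u$.

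Put $m=\rho(1)-\rho(0)>0$. If $x_i\ge u$ then $v_i\ge m$, and if $x_i\le-u$ then $v_i\le-m$. Lemma 2(a) therefore gives $16mu\le\|K\|^2\|w-w'\|^2$ for all $w\in E$ and $w'\in-E$.

The function $\operatorname{dist}(w,-E)-\operatorname{dist}(w,E)$ is 2-Lipschitz. It is odd, so it has mean zero, and it is at least $c\sqrt u$ on $E$. Fact 1(d) completes the proof. ∎

### 4.4 Universality without Strong Convexity

Put $q(\lambda)=\lambda/(\lambda+\omega)$. Then $\psi=(\alpha-q)/(\alpha(1-\alpha))$ and $\gamma c_2=\int q(1-q)\,d\mu/(\alpha(1-\alpha))$. It follows that

$$\int\psi\,d\mu=0,\qquad\alpha(1-\alpha)c_1+\gamma c_2=1.\tag{8}$$

**Lemma 4.** Under the hypotheses of claim 3, the equations (3) have a solution.

The proof is in Appendix B. Fix any solution. Write $\eta=\eta_\gamma$ and $V(u)=\gamma(u-\eta(u))$, so that $V(u)\in\partial\rho(\eta(u))$.

**Step 1: Representation of the data.** Since $\rho$ is even, $\hat x=S\hat\beta$ minimizes $\mathcal L_y$ with $y=Jb+\epsilon$. The set of minimizers depends only on $A$ and $J^\top y$, so we may take $J=A^{1/2}$.

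Let $[0,C_0]$ contain the spectrum of $A$ for all $N$, and put $s_0=\sigma/\sqrt{C_0}$. With $b$ a function of $\xi^1$ as in Section 4.2, realize the data as

$$y=J(b+s_0\xi^2)+(\sigma^2I-s_0^2A)^{1/2}\xi^3.$$

Since $\mathsf B$ is tame, Lemma 3 applies with $w=(b+s_0\xi^2,\xi^3)$. Hence

$$\max_i\ \mathbb E\max_{\hat x}\hat x_i^4\le C,\tag{9}$$

where the inner maximum is over all minimizers.

**Step 2: An approximate minimizer.** Put $f(w)=\eta(b+w)-b-\alpha w$ and

$$n_2(\lambda)=\frac{s_0\lambda}{\alpha(\lambda+\omega)},\qquad n_3(\lambda)=\frac{\sqrt{\lambda(\sigma^2-s_0^2\lambda)_+}}{\alpha(\lambda+\omega)}.$$

Then $\bar n_2=s_0$ and $\int(n_2^2+n_3^2)\,d\mu=\sigma^2c_2$. Define

$$w^0=\tau\xi^4,\qquad w^{t+1}=\psi(A)f(w^t)+n_2(A)\xi^2+n_3(A)\xi^3.$$

The vector $w^{t+1}$ is the sum of $s_0\xi^2+\bar n_3\xi^3$ and three iterates, namely $\psi(A)f(w^t)$ and $(n_a-\bar n_a)(A)\xi^a$ for $a=2,3$. Its state evolution variable $W^{t+1}$ is Gaussian and independent of $\Xi^1$.

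Suppose that $W^t$ has variance $\tau^2$. The first equation in (3) gives $\mathbb Ef'(W^t)=0$, so $f(W^t)$ is uncorrelated with $Z$, $\Xi^2$ and $\Xi^3$. The second equation then shows that $W^{t+1}$ has variance $\tau^2$. By induction this is a Lipschitz VAMP algorithm, and Lemma 1 applies with $k_1=c_1$ and $k_2=\sigma^2c_2$. Since $0\le\eta'\le1$, (8) gives

$$\vartheta=c_1\mathbb E(\eta'-\alpha)^2\le c_1\alpha(1-\alpha)<1.$$

Let $u^t=b+w^t$, $x^t=\eta(u^t)$ and $v^t=V(u^t)$. Using $\gamma(1-\alpha)=\alpha\omega$, we find

$$e^t:=J^\top(y-Jx^t)-v^t=\alpha(A+\omega I)(w^{t+1}-w^t).$$

Thus $\limsup_NN^{-1}\mathbb E\|e^t\|^2\le C\vartheta^t$.

By Corollary 1(a), $(Sx^t;\beta_\star)\Rightarrow(\eta(\mathsf B+\tau\mathsf Z);\mathsf B)$ for every $t$. It therefore suffices to prove

$$\lim_{t\to\infty}\limsup_{N\to\infty}N^{-1}\mathbb E\max_{\hat x}\|\hat x-x^t\|^2=0.\tag{10}$$

**Step 3: The subgradients agree.** Suppose that (10) fails. Let $\hat x$ be a measurably chosen minimizer farthest from $x^t$, and let $I$ be a uniform random index. Choose a sequence of pairs $(t,N)$, with $t\to\infty$ and $N\to\infty$ fast enough, along which:

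- $\mathbb E(\hat x_I-x_I^t)^2\ge\varepsilon_0>0$;
- $N^{-1}\mathbb E\|e^t\|^2\to0$;
- the law of $u_I^t$ converges in the Wasserstein-2 metric;
- the quantity in Corollary 1(b), with $a=2$, tends to zero for the three iterates in $w^t$.

Let $\hat r$ and $\hat v$ be the residual and subgradient of $\hat x$. Since $\hat v-v^t=e^t-A(\hat x-x^t)$,

$$\|J(\hat x-x^t)\|^2+\langle\hat v-v^t,\hat x-x^t\rangle=\langle e^t,\hat x-x^t\rangle.$$

Both terms on the left are nonnegative. By (9), the right side has expectation $o(N)$. Hence $\mathbb E\|J(\hat x-x^t)\|^2=o(N)$, and then $\mathbb E\|\hat v-v^t\|^2=o(N)$. Moreover $\langle\hat v,x^t-\hat x\rangle=\langle\hat r,J(x^t-\hat x)\rangle$ and $\|\hat r\|\le\|y\|$. We conclude that

$$\mathbb E\big(\hat v_I-V(u_I^t)\big)^2\to0,\qquad\mathbb E\,V(u_I^t)(x_I^t-\hat x_I)\to0.\tag{11}$$

**Step 4: Locating a coordinate inside an affine piece of $\rho$.** The subgradient determines $\hat x_I$ only up to an interval on which $\rho$ is affine. To find its position there, replace $\xi_I^2$ by an independent copy $\tilde\xi$, and put $\Delta=s_0(\tilde\xi-\xi_I^2)$.

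This changes $y$ by exactly $\Delta Je_I$. By Corollary 1(b), it changes $u_I^t$ by $\Delta+o(1)$ in $L^2$. Resampling preserves the joint law of $I$ and the inputs, so by (11) the new value of $\hat v_I$ is $V(u_I^t+\Delta)+o(1)$.

Pass to a weak limit $(\mathsf X,\mathsf U,\mathsf G,\tilde{\mathsf G})$ of $(\hat x_I,u_I^t,\xi_I^2,\tilde\xi)$. The graph of $\partial\rho$ is closed, so $V(\mathsf U)\in\partial\rho(\mathsf X)$. By Lemma 2(b), almost surely

$$\big(V(\mathsf U+\Delta)-V(\mathsf U)\big)^2\le2C_0\big[\rho(\mathsf X+\Delta)-\rho(\mathsf X)-\Delta V(\mathsf U)\big]\tag{12}$$

for $\Delta=s_0(\tilde{\mathsf G}-\mathsf G)$. The Gaussian $\tilde{\mathsf G}$ is independent of the other three variables, and both sides are continuous in $\Delta$. So almost surely (12) holds for all real $\Delta$.

The interval $\mathcal I=\{x:V(\mathsf U)\in\partial\rho(x)\}$ contains both $\mathsf X$ and $\eta(\mathsf U)$. If $\mathsf X+\Delta\in\mathcal I$, the right side of (12) vanishes. Then $V(\mathsf U+\Delta)=V(\mathsf U)$, which implies $\eta(\mathsf U)+\Delta=\eta(\mathsf U+\Delta)\in\mathcal I$. Thus translation by $\eta(\mathsf U)-\mathsf X$ maps $\mathcal I$ into itself.

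If $\eta(\mathsf U)>\mathsf X$, then $\mathcal I$ is unbounded above, and $V(\mathsf U)>0$ because $\rho$ is coercive. Likewise, $\eta(\mathsf U)<\mathsf X$ forces $V(\mathsf U)<0$. So $V(\mathsf U)(\eta(\mathsf U)-\mathsf X)>0$ whenever $\mathsf X\ne\eta(\mathsf U)$.

The squares of $\hat x_I$ and $u_I^t$ are uniformly integrable, by (9) and the choice of the sequence. By (11), the product $V(\mathsf U)(\eta(\mathsf U)-\mathsf X)$ therefore has mean zero, so $\mathsf X=\eta(\mathsf U)$ almost surely. Uniform integrability also gives $\mathbb E(\mathsf X-\eta(\mathsf U))^2\ge\varepsilon_0$, a contradiction. This proves (10) and claim 3. ∎

## 5. Proof of Theorem 2

**Roadmap.** Failure needs only an approximate descent direction, which Section 5.1 constructs. Success needs a dual certificate whose constraints hold at every coordinate. Section 5.2 shows that Theorem 3 applies conditionally on the support. Section 5.3 shows how to remove rare violations of the constraints. Section 5.4 builds the certificate.

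Write $s=\operatorname{sign}(\beta_\star)$, and let $\Omega$ be its support. Let $a>0$ attain the minimum in (5). Put $\alpha_0=\mathbb P(|\mathsf Z|<a)$ and $g_0(x)=x-\operatorname{soft}(x;a)$. Then

$$\chi a=(1-\chi)\mathbb E(|\mathsf Z|-a)_+,\qquad\alpha_0=\mathbb Eg_0(\mathsf Z)^2+\frac{\chi a^2}{1-\chi},\qquad(1-\chi)\alpha_0=1-\delta_*.\tag{13}$$

The first identity is stationarity in $a$. The second follows from it and $\alpha_0=\mathbb E\mathsf Zg_0(\mathsf Z)$. The third follows by expanding $\mathbb E(\mathsf Z-g_0(\mathsf Z))^2$ in (5).

### 5.1 Failure below the Threshold

Assume $\delta<\delta_*$. The matrix $A=I-P$ satisfies the conditions of Definition 1, with $\mu$ the Bernoulli law of mean $1-\delta$. Realize $s$ as an odd function of $\xi^1$. Define

$$g(w;s)=\begin{cases}w+bs,&s\ne0,\\ \operatorname{soft}(w;a),&s=0.\end{cases}$$

For standard Gaussian $w$, (13) and (5) give $\mathbb Eg'=\delta_*$ and $\mathbb Eg^2=\delta_*+\chi(b^2-a^2)$. We can therefore choose $b>a$ so that $\delta\,\mathbb Eg^2=\delta_*^2$. Put $f=g-\delta_*w$ and

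$$w^0=\xi^2,\qquad w^{t+1}=\frac{A-(1-\delta)I}{\delta_*(1-\delta)}f(w^t).$$

With $k_1=\delta/(\delta_*^2(1-\delta))$, we have $k_1\mathbb Ef^2=1$ and $\mathbb Ef'=0$. So this is a Lipschitz VAMP algorithm, and Lemma 1 applies with $\tau=1$, $k_2=0$ and

$$\vartheta=\frac{\delta(1-\delta_*)}{\delta_*(1-\delta)}<1.$$

The vector $h=Af(w^t)/(1-\delta)$ lies in $\ker X$ and equals $g(w^t)+\delta_*(w^{t+1}-w^t)$. By Corollary 1(a) and (13),

$$\frac1N\Big(\sum_{i\in\Omega}s_ih_i-\sum_{i\notin\Omega}|h_i|\Big)\ge\chi(b-a)-2\vartheta^{t/2}-o_{\mathbb P}(1).$$

For a large fixed $t$, this is positive with high probability. Then $\beta_\star-\varepsilon h$ is feasible and has smaller $\ell_1$ norm for small $\varepsilon>0$. ∎

### 5.2 Conditioning on the Support

From now on $\delta>\delta_*$. In particular $\chi<\delta$. Let $\Pi$ be the coordinate projection onto $\Omega$, and put

$$\ell=\log\log N,\qquad\Psi=P-(M/N)I,\qquad D=\Pi-\chi I,\qquad W_n=\Psi(D\Psi)^n.$$

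**Lemma 5.** With probability tending to one,

$$\max_{n\le\ell^2}\|W_n\|_\infty\le e^{-\ell^5/2}.\tag{14}$$

*Proof.* Let $a_n=\max_{m\le n}\big\|\|W_m\|_\infty\big\|_{L^{p_N}}$. Every $W_m$ has operator norm at most one.

Flipping the membership of $k$ changes $D$ by $\pm e_ke_k^\top$. The resulting change in $(W_n)_{ij}$ is a sum of fewer than $2^n$ terms. Each is at most $|(W_m)_{ik}||(W_{m'})_{kj}|$ in absolute value, where $m,m'<n$ depend on the term but not on $k$. By Fact 1(c),

$$\|(W_n)_{ij}-\mathbb E(W_n)_{ij}\|_{L^{p_N}}\le C\sqrt{p_N}\,2^na_{n-1}.$$

For the mean, write $\mathbb E(W_n)_{ij}=\sum_k\Psi_{ik}\mathbb E[D_{kk}(W_{n-1})_{kj}]$. Since $\mathbb ED_{kk}=0$, the last expectation is bounded by the mean absolute change in $(W_{n-1})_{kj}$ when $k$ is flipped. That change is a sum of fewer than $2^n$ terms bounded by $\|W_m\|_\infty|(W_{m'})_{kj}|$. The Cauchy–Schwarz inequality in $k$ gives $|\mathbb E(W_n)_{ij}|\le2^na_{n-1}$.

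Hence $a_n\le C\sqrt{p_N}\,2^na_{n-1}$. By (6), $a_n\le\exp(O(\ell^4)-\ell^5)$ for $n\le\ell^2$. Markov's inequality and a union bound finish the proof. ∎

When $P_{\Omega\Omega}$ is invertible, let $G$ be its inverse, padded with zeros to size $N\times N$. Put

$$Q=P-PGP,\qquad q=\frac{M-|\Omega|}{N-|\Omega|}.$$

The matrix $Q$ is the orthogonal projection onto $\{u\in\operatorname{range}P:u_\Omega=0\}$. Its trace is $M-|\Omega|$. For the partition $\{\Omega,\Omega^c\}$, we therefore have $\langle Q\rangle=q(I-\Pi)$.

**Lemma 6.** Let $\Omega$ be a deterministic sequence of sets satisfying (14), $|\Omega|/N\to\chi$ and $\lambda_{\min}(P_{\Omega\Omega})\ge c$. Then the algebra generated by $\mathcal D$, $P$ and $G$ is generic for the partition $\{\Omega,\Omega^c\}$.

*Proof.* Fix an element $K$ of the algebra. Truncate the series $G=\sum_{j\ge0}\Pi(\Pi-\Pi P\Pi)^j$ after $\lceil\ell^{3/2}\rceil$ terms. This changes $K$ by a negligible amount in operator norm.

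What remains is a linear combination of products of $O(\ell^{3/2})$ factors $\Psi$ and $D$. We have $\Psi^2\in\operatorname{span}(I,\Psi)$ and $D^2\in\operatorname{span}(I,D)$, with bounded coefficients. So it is also a linear combination of $I$, $D$ and matrices $D^jW_nD^k$ with $j,k\in\{0,1\}$ and $n\le\ell^2$. The absolute values of the coefficients sum to $e^{O(\ell^{3/2})}$.

By (14), $K$ is within negligible entrywise distance of a diagonal matrix that is constant on each block. The same then holds for $\langle K\rangle$, and the lemma follows. ∎

Lemma 6 holds for every such sequence, so its conclusions are uniform over any family of sets that satisfy its hypotheses at a common rate. This allows us to apply it conditionally on a random $\Omega$. To verify the eigenvalue hypothesis we use the random paving theorem of Bourgain and Tzafriri. The form below follows from the cited moment bound by Markov's inequality.

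**Fact 2** ([BT]; [Tro1, Theorem 5]). For every $\varepsilon>0$ there is $\chi_0>0$ with the following property. Let $K$ be an $n\times n$ matrix with $\|K\|\le1$ and $\|K\|_\infty\le(\log n)^{-3}$. Let $R$ contain each index independently, with a common probability at most $\chi_0$. Then $\mathbb P(\|K_{RR}\|>\varepsilon)\to0$ as $n\to\infty$, uniformly in $K$.

**Lemma 7.** There is $c>0$ such that $\lambda_{\min}(P_{\Omega\Omega})\ge c$ with probability tending to one. Moreover $N^{-1}\operatorname{tr}G\to\chi/q_0$ in probability, where $q_0=(\delta-\chi)/(1-\chi)$.

*Proof.* Apply Fact 2 with $\varepsilon=(\delta-\chi)/4$, and choose an integer $m$ with $\chi/(m(1-\chi))\le\chi_0$. Take independent uniform variables $U_i$ on $[0,1]$. Put $\Omega_j=\{i:U_i\le j\chi/m\}$, so that $\Omega_m$ has the law of $\Omega$. We prove the first claim for $\Omega_j$ by induction on $j$.

Let $Q_j$ and $q_j$ correspond to $\Omega_j$. With high probability $q_j\ge2\varepsilon$, and the entries of $Q_j-q_jI$ on $\Omega_j^c$ are negligible. For $j=0$ this is (6). For $j\ge1$ it follows from the induction hypothesis and Lemmas 5 and 6, applied at density $j\chi/m$.

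Given $\Omega_j$, the set $R=\Omega_{j+1}\setminus\Omega_j$ is a Bernoulli subset of $\Omega_j^c$ with density at most $\chi_0$. By Fact 2, $(Q_j)_{RR}\succeq\varepsilon I$ with high probability. This matrix is the Schur complement of $P_{\Omega_j\Omega_j}$ in $P_{\Omega_{j+1}\Omega_{j+1}}$. The block inversion formula completes the induction.

For the trace, note that $G_{kk}$ is the reciprocal of the entry $Q_{kk}$ computed for the set $\Omega\setminus\{k\}$. Let $k$ be uniform on $[N]$. The law of $(\Omega\setminus\{k\},k)$ given $k\in\Omega$ equals the law of $(\Omega,k)$ given $k\notin\Omega$. So by Lemma 6, $G_{kk}\to1/q_0$ in probability given $k\in\Omega$. Since $\|G\|\le1/c$ with high probability, we may average over $k$. ∎

### 5.3 Removing Rare Large Coordinates

**Lemma 8.** For each $q_1>0$ there is a constant $C_*$ with the following property. Let $Q$ be an orthogonal projection on $\mathbb R^n$, $n\le N$, with diagonal entries at least $q_1$ and negligible off-diagonal entries. Fix $\Lambda,\varepsilon>0$. Let $r\in\mathbb R^n$ be an odd, $\Lambda$-Lipschitz function of a standard Gaussian vector, with

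$$\max_j\mathbb P(|r_j|>\varepsilon)\le(2+\Lambda/\varepsilon)^{-C_*}.$$

Then, for large $N$, with probability at least $1-1/N$ there is $u\in\operatorname{range}Q$ such that $\|r-u\|_\infty\le4\varepsilon$.

*Proof.* Put $K=I-Q\operatorname{diag}(Q)^{-1}$. Its diagonal vanishes, $\|K\|_\infty$ is negligible, and $\|K\|\le\kappa:=1+1/q_1$. With $\varepsilon_t=2^{-t}\varepsilon$, define

$$r^0=r,\qquad r^{t+1}=K\operatorname{soft}(r^t;2\varepsilon_t).$$

Each $r^t$ is odd and $\kappa^t\Lambda$-Lipschitz. The difference $r^t-r^{t+1}$ lies within $\ell_\infty$ distance $2\varepsilon_t$ of $\operatorname{range}Q$. Let $\pi_t=\max_j\mathbb P(|r_j^t|>\varepsilon_t)$.

Almost everywhere, $\|\nabla r_i^{t+1}\|\le\kappa^t\Lambda Y_i$, where

$$Y_i^2=\sum_jK_{ij}^2\,\min\big\{1,(|r_j^t|/\varepsilon_t-1)_+\big\}^2.$$

We have $\mathbb EY_i\le\kappa\sqrt{\pi_t}$, and $Y_i$ is Lipschitz with constant $\|K\|_\infty\kappa^t\Lambda/\varepsilon_t$. Also $\mathbb Er_i^{t+1}=0$ by oddness. Applying Fact 1(a) first to $r_i^{t+1}$ and then to $Y_i$ gives

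$$\frac{\|r_i^{t+1}\|_{L^p}}{\varepsilon_{t+1}}\le C\kappa\Big(h_t\sqrt{p\pi_t}+p\,h_t^2\|K\|_\infty\Big),\qquad h_t=(2\kappa)^t(2+\Lambda/\varepsilon).\tag{15}$$

Put $p_t=2^tC_*\log(2+\Lambda/\varepsilon)$, and let $T$ be the first $t$ with $p_t\ge2\log N$. We show that $\pi_t\le e^{-p_t}$ for all $t\le T$. For $t=0$ this is the hypothesis.

Suppose it holds for some $t<T$, and take $p=2p_t$ in (15). If $C_*$ is large in terms of $\kappa$, the first term on the right is at most $1/(2e)$ for every $t$. The second term tends to zero uniformly in $t<T$, because $p$ and $h_t$ are bounded by a power of $\log N$. Markov's inequality gives $\pi_{t+1}\le e^{-p_{t+1}}$.

Thus $\|r^T\|_\infty\le\varepsilon_T$ with probability at least $1-1/N$. The lemma follows because $\sum_{t<T}2\varepsilon_t+\varepsilon_T\le4\varepsilon$. ∎

### 5.4 Construction of the Dual Certificate

By Lemmas 5 and 7, we may condition on $\Omega$. We treat it as a deterministic sequence that satisfies the hypotheses of Lemma 6 and $N^{-1}\operatorname{tr}G\to\chi/q_0$. For $x$ supported on $\Omega$, define the seminorm

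$$\nu(x)=\min\{\|u_{\Omega^c}\|_\infty:\ u\in\operatorname{range}P,\ u_\Omega=x_\Omega\}.$$

Taking $u=PGx$ shows that $\nu(x)\le C\|x\|$. The columns of $X$ indexed by $\Omega$ are linearly independent. By the dual certificate criterion [FR, Theorem 4.26], $\beta_\star$ is then the unique solution of (4) whenever $\nu(s)<1$.

**Step 1: Parameters.** By (13), the assumption $\delta>\delta_*$ is equivalent to $1-q_0<\alpha_0$. Therefore $g=g_0$ satisfies

$$(1-q_0)\,\mathbb Eg'(\mathsf Z)^2<\alpha^2,\qquad(1-q_0)\Big(\mathbb Eg(\mathsf Z)^2+\frac{\chi a^2}{1-\chi}\Big)<\alpha^2,\qquad\text{where }\alpha=\mathbb Eg'(\mathsf Z).\tag{16}$$

Mollifying $g_0$ gives a smooth odd $g$, with bounded derivatives and $|g|\le a$, that still satisfies (16). Put $f(w)=g(w)-\alpha w$.

Let $L=(I-\Pi)PG$. Its diagonal is zero, and $\|L\|_F^2=\operatorname{tr}G-|\Omega|$. Define $b=b_N>0$ by $k_1\mathbb Ef(\mathsf Z)^2+k_2=1$, where

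$$k_1=\frac{1-q}{q\alpha^2},\qquad k_2=\frac{b^2\|L\|_F^2}{\alpha^2(N-|\Omega|)}.$$

As $N\to\infty$, this equation becomes $\alpha^2=(1-q_0)\big(\mathbb Eg^2+\chi b^2/(1-\chi)\big)$. By (16), $b_N$ exists for large $N$ and converges to some $b_\infty>a$.

Choose a smooth, odd, bounded approximation $\phi$ of the sign function, with bounded derivatives and $\mathbb E\phi(\mathsf Z)^2=1$. We can make $m=\mathbb E\phi(\mathsf Z)\operatorname{sign}\mathsf Z$ close enough to one that, for some $\varepsilon>0$,

$$a+4\varepsilon<b_\infty m.\tag{17}$$

**Step 2: An approximate certificate.** Let $\phi$ act on $\Omega$ and $f$ on $\Omega^c$, each being set to zero on the other block. Define

$$w^0=\xi^2,\qquad w^{t+1}=\frac{Q-\langle Q\rangle}{\alpha q}f(w^t)+\frac b\alpha L\phi(\xi^1).$$

Both matrices are centered elements of the algebra of Lemma 6. In (7) the two summands are uncorrelated, because $f$ and $\phi$ are supported on different blocks.

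On $\Omega^c$, the state evolution is therefore that of Lemma 1 with $\tau=1$. Since $\mathbb Ef'(\mathsf Z)=0$, this is a smooth VAMP algorithm. By (16), $k_1\mathbb Ef'(\mathsf Z)^2\le\vartheta$ for some constant $\vartheta<1$ and all large $N$.

The vector

$$bPG\phi(\xi^1)+q^{-1}Qf(w^t)\tag{18}$$

lies in $\operatorname{range}P$. It equals $b\phi(\xi^1)$ on $\Omega$. On $\Omega^c$ it equals $g(w^t)+r$, where $r=\alpha(w^{t+1}-w^t)_{\Omega^c}$.

**Step 3: An exact certificate.** For $t\ge1$, the vector $r$ is an odd, $C^t$-Lipschitz function of $\xi$, with $C$ independent of $t$. Theorem 3 and Lemma 1 give

$$\limsup_{N\to\infty}\max_j\mathbb P(|r_j|>\varepsilon)\le2\exp(-c\varepsilon^2\vartheta^{-t}).$$

This bound is doubly exponentially small in $t$, while the Lipschitz constant grows only exponentially. So for a large fixed $t$, Lemma 8 applies to $r$ and the restriction of $Q$ to $\Omega^c$.

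Subtract the resulting element of $\operatorname{range}Q$ from (18). This does not change the coordinates in $\Omega$. Hence $\nu(b\phi(\xi^1))\le a+4\varepsilon$ with probability at least $1-1/N$. In all cases $\nu(b\phi(\xi^1))\le C\sqrt N$.

Finally, realize $s$ on $\Omega$ as $\operatorname{sign}\xi^1$. Then $\mathbb E[\phi(\xi^1)\mid s]=ms$, and Jensen's inequality gives

$$\mathbb E\big(bm\,\nu(s)-a-4\varepsilon\big)_+\le\mathbb E\big(\nu(b\phi(\xi^1))-a-4\varepsilon\big)_+\le CN^{-1/2}.$$

By (17), $\nu(s)<1$ with probability tending to one. ∎

## 6. Proof of the Entrywise Universality Principle

The Jacobian of an iterate is a sum of alternating products of centered matrices. We show that such products have negligible entries. It follows that the Stein kernel of each coordinate is nearly constant, which implies that the coordinate is nearly Gaussian.

### 6.1 Key Intermediate Results

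**Depth.** Inputs have depth $0$. The depth of $z^t$ is one more than the largest depth of an argument on which $f_t$ depends. The iterates of depth at most $r$ form a smooth VAMP algorithm.

**Multipliers and words.** A *multiplier* of depth at most $r$ is a matrix $D=\operatorname{diag}(\varphi(z_i;\xi_i))$ that involves only iterates of depth at most $r$. The function $\varphi$ may depend on $N$ and on the block. It is jointly even, and it and each of its derivatives are uniformly bounded.

The *mean* of $D$ is $\bar D=\operatorname{diag}(\mathbb E\varphi(Z_i;\Xi))\in\mathcal D$, and $D$ is *centered* if $\bar D=0$. A *word* is a finite product of multipliers and elements of $\mathfrak A$. It is *reduced* if it has the form $\Psi_0D_1\Psi_1\cdots D_k\Psi_k$, with $k\ge0$ and all factors centered.

Iterates are odd, $O(1)$-Lipschitz functions of $\xi$, so their coordinates have bounded moments. Words are even functions of $\xi$ with operator norm $O(1)$. The diagonal of a multiplier is an $O(1)$-Lipschitz function of $\xi$.

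The multipliers $\operatorname{diag}(\partial_{z^s}f_t)$ are centered, because $f_t$ is divergence-free. The chain rule therefore shows that

$$\partial z^t/\partial\xi^a\ \text{ is a finite sum of terms }RD,\tag{19}$$

where $R$ is a reduced word and $D$ is a multiplier, both of smaller depth than $z^t$.

**Doubling.** For $\theta\in[0,1]$, the iterates $z(\xi)$ and $z(\xi^\theta)$ together form a smooth VAMP algorithm with inputs $(\xi,\xi')$ and the same depths. All functions may depend on $N$, so $\theta$ may be chosen adversarially for each $N$. Every estimate below is therefore uniform in $\theta$.

**Lemma 9.** Call a matrix a *remainder* if it is a finite sum of terms $D_1RD_2$, with $D_1,D_2$ multipliers and $R$ reduced.

(a) Every word is a multiplier plus a remainder.

(b) If $R,R'$ are reduced and $D$ is a multiplier, then $RDR'$ is an element of $\mathcal D$ plus a remainder.

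Neither decomposition increases depth.

*Proof.* For (a), write the word as $D_0K_1D_1\cdots K_kD_k$ with $K_j\in\mathfrak A$. Split each $K_j$ into $\langle K_j\rangle$ and a centered part. Split each inner $D_j$ into $\bar D_j$ and a centered part. The fully centered term is a remainder. After merging adjacent factors, every other term has smaller $k$, so induction applies.

For (b), write $R=R_0D_0\Psi$ and $R'=\Psi'D_0'R_0'$, and put $K=\Psi\bar D\Psi'$. Then

$$RDR'=R(D-\bar D)R'+R_0D_0(K-\langle K\rangle)D_0'R_0'+R_0\big(D_0\langle K\rangle D_0'\big)R_0'.$$

The first two terms are reduced. The third is a shorter product of the original form, so induction applies. If $R$ or $R'$ is a single matrix, omit the missing factors. The third term is then a remainder, or equals $\langle K\rangle\in\mathcal D$ if both are single matrices. ∎

We consider two statements about all smooth VAMP algorithms over $\mathfrak A$.

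- $(\mathrm G_r)$: Theorem 3 holds for the iterates of depth at most $r$.
- $(\mathrm W_r)$: $\|R\|_\infty$ is negligible for every reduced word $R$ of depth at most $r$.

**Proposition 1.** $(\mathrm G_r)$ and $(\mathrm W_{r-1})$ imply $(\mathrm W_r)$. For $r=0$ the second hypothesis is not needed.

**Proposition 2.** $(\mathrm G_r)$ and $(\mathrm W_r)$ imply $(\mathrm G_{r+1})$.

Since $(\mathrm G_0)$ is trivial, the two propositions prove Theorem 3.

### 6.2 Proof of Proposition 1

Let $W$ be a reduced word of depth at most $r$. We use induction on its number of multipliers. If there are none, the claim is part of Definition 4. The letter $d$ denotes the diagonal of a multiplier $D$.

**Fluctuations.** Summing over the factorizations $W=R_1DR_2$, we have

$$\nabla W_{ij}=\sum\sum_k(R_1)_{ik}(R_2)_{kj}\nabla d_k.$$

Its norm is at most $C\sum\|R_1\|_\infty$, and each $R_1$ is a shorter reduced word. By Fact 1(a), $\|W-\mathbb EW\|_\infty$ is negligible.

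**The mean.** Write $W=\Psi DV$ and $x_k=\Psi_{ik}$, so that $\|x\|\le C$. Then

$$\mathbb EW_{ij}=\sum_kx_k\,\mathbb Ed_k\,\mathbb EV_{kj}+\sum_kx_k\operatorname{Cov}(d_k,V_{kj}).$$

The first sum is negligible, because $\max_k|\mathbb Ed_k|$ is negligible by $(\mathrm G_r)$.

For the second sum, use Fact 1(b) and differentiate $V$ at each factorization $V=RD'V'$. Here $R$ is a shorter reduced word. By the chain rule and (19), the inner product $\langle(\nabla d_k)(\xi^\theta),\nabla d_l'(\xi)\rangle$ is a finite sum of terms $o_kU_{kl}o_l'$, where:

- $o$ and $o'$ are first derivatives of even functions, so they are odd, $O(1)$-Lipschitz vectors with bounded coordinates;
- $U$ is a word of depth at most $r-1$ in the doubled algorithm, and $U=I$ if $r=0$.

We must therefore bound the expectation of $\sum_ly_l(U)\,o_l'V'_{lj}$, where

$$y_l(U)=\sum_kx_ko_kU_{kl}R_{kl}.$$

That sum is at most $C\|y(U)\|$ in absolute value. We show that $\mathbb E\|y(U)\|^2$ is negligible for every word $U$ of depth at most $r-1$, by a second induction on the number of multipliers in $U$.

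The vector $y(U)$ is an odd function of $(\xi,\xi')$, so it has mean zero. By Fact 1(a) with $p=2$, it is enough to bound the Frobenius norm of its Jacobian. By the chain rule, it is enough to bound the partial Jacobians with respect to $o$ and to the diagonal of each multiplier in $R$ or $U$. Put $\Theta=\operatorname{diag}(x_ko_k)$, so that $\|\Theta\|_F\le C$.

1. *The vector $o$.* The partial Jacobian has entries $x_kU_{kl}R_{kl}$. Its Frobenius norm is at most $C\|R\|_\infty$.

2. *A multiplier in $R=R_1D''R_2$.* The entries are $(R_1^\top\Theta U)_{nl}(R_2)_{nl}$. The Frobenius norm is at most $C\|R_2\|_\infty$.

3. *A multiplier in $U=U_1D''U_2$.* The entries are $(U_1^\top\Theta R)_{nl}(U_2)_{nl}$. By Lemma 9(a) and $(\mathrm W_{r-1})$, $U_2$ is a multiplier plus a matrix $E$ with $\|E\|_\infty$ negligible. The diagonal of $U_1^\top\Theta R$ is $y(U_1)$. So the Frobenius norm is at most $C\|y(U_1)\|+C\|E\|_\infty$.

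The two induction hypotheses make all three bounds negligible in $L^2$, uniformly in $i$ and $\theta$. Hence $\|\mathbb EW\|_\infty$ is negligible. ∎

### 6.3 Proof of Proposition 2

Consider an algorithm of depth at most $r+1$. By (19) and $(\mathrm W_r)$, the derivatives $\partial z_i^t/\partial\xi_i^a$ are negligible. This is the second assertion of Theorem 3.

For the first assertion, fix $i$ and put $Y=(z_i;\xi_i)$. This vector has mean zero. Define

$$\Gamma_{uv}=\int_0^1\langle(\nabla Y^u)(\xi^\theta),\nabla Y^v(\xi)\rangle\,d\theta.$$

By Fact 1(b) and truncation, every smooth $h$ with polynomially bounded derivatives satisfies

$$\mathbb E\,Y^uh(Y)=\sum_v\mathbb E\,\Gamma_{uv}\,\partial_vh(Y).\tag{20}$$

There are three kinds of entries of $\Gamma$.

- If $u$ and $v$ are inputs, then $\Gamma_{uv}=\mathbf 1\{u=v\}$.
- If exactly one of them is an input, then $\Gamma_{uv}$ is negligible, as just shown.
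- If both are iterates, then by (19) the integrand is a finite sum of diagonal entries of products $RDR'$ in the doubled algorithm. By Lemma 9(b) and $(\mathrm W_r)$, $\Gamma_{uv}$ differs negligibly from a deterministic number that depends on $i$ only through its block.

We now identify that number for the iterates $z^s$ and $z^t$. Since $\mathbb E\Gamma_{st}=\mathbb Ez_i^sz_i^t$, we may average over the block $\mathcal B$ that contains $i$. Let $\Pi_{\mathcal B}$ be its coordinate projection, and put

$$K=\Psi_s^\top\Pi_{\mathcal B}\Psi_t,\qquad z'=(K-\langle K\rangle)f_t.$$

Then

$$\sum_{j\in\mathcal B}\mathbb Ez_j^sz_j^t=\mathbb E\,f_s^\top\langle K\rangle f_t+\mathbb E\,f_s^\top z'.$$

By $(\mathrm G_r)$, the first term equals $\operatorname{tr}(K\Phi^{st})=\operatorname{tr}(\Pi_{\mathcal B}\Psi_s\Phi^{st}\Psi_t^\top)$, up to $N$ times a negligible error.

For the second term, append $z'$ to the algorithm. It has depth at most $r+1$. Apply (20) to $\mathbb E\,z_j'f_s(z_j;\xi_j)$. The input terms are negligible. In each iterate term, $\Gamma$ is nearly constant, and $\mathbb E\,\partial_vf_s(z_j;\xi_j)$ is negligible by $(\mathrm G_r)$ and the divergence-free property.

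Dividing by $|\mathcal B|\ge cN$ recovers (7). Thus $\Gamma-\Sigma$ is negligible, where $\Sigma$ is the covariance of $\mathsf Y=(Z_i;\Xi)$.

Take $\mathsf Y$ independent of $(\xi,\xi')$. Interpolation and (20) give

$$\mathbb E\varphi(Y)-\mathbb E\varphi(\mathsf Y)=\frac12\int_0^1\sum_{u,v}\mathbb E\Big[(\Gamma_{uv}-\Sigma_{uv})\,\partial_u\partial_v\varphi\big(\sqrt w\,Y+\sqrt{1-w}\,\mathsf Y\big)\Big]dw.$$

By the Cauchy–Schwarz inequality, this is negligible uniformly in $i$. ∎

## 7. Discussion and Future Work

Several restrictions remain. Claim 3 of Theorem 1 requires an even regularizer and a tame prior, because Lemma 3 relies on symmetry and concentration. We do not know whether either condition is necessary. Theorem 2 covers real matrices and symmetric signs, while the experiments in [MJGD] also include complex frames and nonnegative signals.

The weakest incoherence that implies the Gaussian threshold is also unknown. Condition (6) is sufficient, and Section 2 shows that $O((\log N)^{-1/2})$ is not.

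## Appendix A. Proof of Corollary 1

We use one block. By Definition 1, the algebra generated by $\mathcal D$ and $A$ is generic.

**Step 1: Smooth algorithms.** We first prove (a) and (b) for a smooth VAMP algorithm whose state evolution covariance converges as $N\to\infty$. Property (b) follows from Theorem 3 and the Poincaré inequality in the single variable $\xi_i^a$.

For $H\in C_c^\infty$, the average in (a) has the right limiting mean by Theorem 3. Its variance is $O(1/N)$ by Fact 1(a).

A general $H$ satisfies $|H(z;\xi)|\le|H(0;\xi)|+L(\xi)^2+C\|z\|^2$. Each $\xi_i$ has the law of $\Xi$, and the $z_i$ have bounded moments. So multiplying $H$ by a smooth cutoff to $\|z\|\le R$ causes an $L^1$ error that tends to zero as $R\to\infty$, uniformly in $N$.

The truncated function $H_R$ is an integrable map from $\xi$ to the separable space $C_0(\mathbb R^T)$. Hence there are $H'\in C_c^\infty$ with $\mathbb E\sup_z|H_R-H'|(z;\Xi)$ arbitrarily small. This proves (a).

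**Step 2: Approximation.** We claim that for every $\varepsilon>0$ there is a smooth algorithm $\tilde z$ as in Step 1, with the same inputs, such that:

- its limiting covariance is within $\varepsilon$ of the covariance of $Z$;
- $\limsup_NN^{-1}\mathbb E\|z^t-\tilde z^t\|^2\le\varepsilon$ for all $t\le T$.

The claim transfers (a) to $z$ by the Cauchy–Schwarz inequality. It transfers (b) because $\xi^{(i)}$ has the same law as $\xi$.

We prove the claim by induction on $T$. Fix $\varepsilon_1>0$, and choose an odd $h\in C_c^\infty$ with $\mathbb E(f_T-h)^2(Z;\Xi)<\varepsilon_1$. Then approximate the first $T-1$ iterates with an accuracy $\varepsilon_2$, to be taken small depending on $h$. Let $\tilde Z$ be the state evolution of this approximation, and put

$$\tilde f_T(z;\xi)=h(z;\xi)-k^\top z,\qquad k=\mathbb E\nabla_zh(\tilde Z;\Xi).$$

This function is smooth, odd and divergence-free.

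Let $N\to\infty$ and then $\varepsilon_2\to0$. By Gaussian integration by parts, the variance of $k^\top\tilde Z$ tends to the squared norm of the projection of $h(Z;\Xi)$ onto the span of $Z^1,\dots,Z^{T-1}$. This is less than $\varepsilon_1$, because $f_T(Z;\Xi)$ is orthogonal to that span.

Now apply Step 1 to $(f_T-h)^2$, and use that $f_T$ is Lipschitz in $z$. For small $\varepsilon_2$ we obtain

$$\limsup_NN^{-1}\mathbb E\|f_T(z;\xi)-\tilde f_T(\tilde z;\xi)\|^2\le C\varepsilon_1.$$

The same bound holds for $f_T(Z;\Xi)-\tilde f_T(\tilde Z;\Xi)$ in $L^2$, under a coupling in which $Z$ and $\tilde Z$ are close.

Finally, choose a polynomial $\tilde\psi$ within $\varepsilon_1$ of $\psi_T$ on an interval that contains all the spectra. Set

$$\tilde z^T=\big(\tilde\psi(A)-N^{-1}\operatorname{tr}\tilde\psi(A)\,I\big)\tilde f_T(\tilde z;\xi).$$

The subtracted constant converges to $\int\tilde\psi\,d\mu$, which is at most $\varepsilon_1$ in absolute value. Taking $\varepsilon_1$ small proves both parts of the claim. ∎

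## Appendix B. Proof of Lemma 4

Put $\mathsf U=\mathsf B+\tau\mathsf Z$ and $m_1=\int\lambda\,d\mu$. Let $E_1(\omega,\tau)$ and $E_2(\omega,\tau)$ be the left side minus the right side of the two equations in (3). Both are continuous, since $\mathbb E\eta_\gamma'(\mathsf U)=\mathbb E[\mathsf Z\eta_\gamma(\mathsf U)]/\tau$ and $|\eta_\gamma(u)|\le|u|$.

As $\omega\to\infty$, we have $\alpha\to0$, $\gamma\to m_1$ and $c_2\to1/m_1$, while $c_1$ stays bounded. As $\omega\to0$, we have $\alpha\to\alpha_+:=\mu((0,\infty))>0$. The parameter $\gamma$ is a weighted average of $\lambda$, so it is bounded.

**Small $\tau$.** The Cauchy–Schwarz inequality gives $c_2\ge1/m_1$. Choose $\tau_0>0$ with $\tau_0^2<\sigma^2/m_1$. Then $E_2(\omega,\tau_0)<0$ for all $\omega$.

**Large $\tau$.** We claim that there is $\tau_1>\tau_0$ such that $E_1(\omega,\tau_1)=0$ implies $E_2(\omega,\tau_1)>0$.

Put $h=\eta_\gamma(\mathsf U)-\mathsf B$ and $v=\gamma(\tau\mathsf Z-h)$, so that $v\in\partial\rho(\eta_\gamma(\mathsf U))$. If $E_1=0$, then

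$$\mathbb E(h-\alpha\tau\mathsf Z)^2=\alpha(1-\alpha)\tau^2-\mathbb E[hv]/\gamma.$$

By (8) and convexity,

$$\gamma E_2=\gamma c_2(\gamma\tau^2-\sigma^2)+c_1\mathbb E[hv],\qquad\mathbb E[hv]\ge\mathbb E\rho(\eta_\gamma(\mathsf U))-\mathbb E\rho(\mathsf B).\tag{21}$$

Suppose that $E_1=0$ and $E_2\le0$ along a sequence with $\tau\to\infty$. Pass to a subsequence on which $\omega$ converges in $[0,\infty]$. If the limit is positive, then (21) gives $\gamma E_2\to\infty$, a contradiction.

Suppose instead that $\omega\to0$. We have

$$\alpha\tau=\mathbb E\mathsf Z\eta_\gamma(\mathsf U)\le\big(\mathbb E|\eta_\gamma(\mathsf U)|\big)^{1/2}\big(\mathbb E|\mathsf U|\mathsf Z^2\big)^{1/2},$$

so $\mathbb E|\eta_\gamma(\mathsf U)|\ge c\tau$. Since $\rho$ grows at least linearly, $\mathbb E[hv]\to\infty$. As $0<\gamma c_2\le1$, (21) now forces $\gamma\to0$ and $c_1\to0$. But $\gamma,\omega\to0$ implies $\psi(\lambda)\to-1/\alpha_+$ for each $\lambda>0$. Fatou's lemma then gives $\liminf c_1\ge1/\alpha_+$. This contradiction proves the claim.

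**Small and large $\omega$.** For every $\gamma>0$ we have $0<\mathbb E\eta_\gamma'(\mathsf U)<1$. Indeed, $\mathsf U$ has a positive density, and both $\eta_\gamma(u)$ and $u-\eta_\gamma(u)$ are nondecreasing and nonconstant. By compactness, there is a large $\omega_1$ with $E_1(\omega_1,\cdot)>0$ on $[\tau_0,\tau_1]$.

Now let $\omega\to0$, along a subsequence on which $\gamma$ and $\tau\in[\tau_0,\tau_1]$ converge. There are two cases.

- If $\gamma\to0$, then $\eta_\gamma\to0$ pointwise, because $0$ is the unique minimizer of $\rho$. Hence $E_1\to-\alpha_+$.
- If $\gamma$ has a positive limit, then $1-\alpha=\omega\alpha/\gamma\to0$. Hence $E_1$ again has a negative limit.

So there is a small $\omega_0<\omega_1$ with $E_1(\omega_0,\cdot)<0$ on $[\tau_0,\tau_1]$.

**Conclusion.** Consider the rectangle $[\omega_0,\omega_1]\times[\tau_0,\tau_1]$. For a large constant $K$, the function $E_2+K(\tau-\tau_0)|E_1|$ is negative on the side $\tau=\tau_0$ and positive on the side $\tau=\tau_1$. The function $E_1$ has opposite signs on the other two sides. By the Poincaré–Miranda theorem, the two functions have a common zero. At that point $E_1=E_2=0$. ∎
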